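\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\un}{\mathsf u}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Cutoff for product replacement on large finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mixing time of the product replacement graph $\Gamma_n(G)$ up to a constant factor, for every finite group and every starting tuple, when $n$ lies between a power of $\log|G|$ and $\exp((\log|G|)^{c})$. It is $n\log|G|/\log n+n\log\Delta$, where $\Delta$ is the diameter of the initial Cayley graph. When the first term dominates, as it does for symmetric groups, the walk has cutoff at $n\log|G|/\log n$. For simple groups of Lie type of bounded rank, the same cutoff holds from almost every tuple, however slowly $n$ tends to infinity.
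\end{abstract}

\maketitle

\section{Introduction}

The \emph{product replacement algorithm}~\cite{CLMNO} is the standard source of random elements in computational group theory. It stores a generating $n$-tuple of a finite group $G$, and repeatedly multiplies one entry by another. This is the random walk on the \emph{product replacement graph} $\Gamma_n(G)$, and the basic question is how long the walk takes to mix (see~\cite{P1}).

Early bounds are due to Diaconis and Saloff-Coste~\cite{DS} and Pak~\cite{P2}. Lubotzky and Pak~\cite{LP} linked the question to property $(T)$ for $\Aut(F_n)$. That link led to the conjecture that $\Gamma_n(G)$ is non-amenable for infinite $G$ and large $n$, which Malyshev~\cite{Mal} proved for uniformly non-amenable groups and for $\mathbb Z$-large groups. Property $(T)$ is now known for $n\ge4$~\cite{KNO,KKN,Nit}. It settles the conjecture, and gives mixing time $O(n^2\log|G|)$ on every component for finite~$G$.

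A spectral gap does not identify the mixing time, however. For fixed $G$, Peres, Tanaka and Zhai~\cite{PTZ} proved cutoff at $\frac32n\log n$. For $G=\mathbb F_2^d$, Ben-Hamou~\cite{BH} and Pillai and Smith~\cite{PS} placed the mixing time between the orders $nd/\log n$ and $nd\log n$; see also~\cite{BO}. Counting the trajectories of the walk gives the lower bound
$$t_*=\frac{n\log|G|}{\log n}.$$
We show that for growing groups, abelian or not, this bound is usually the truth, including the constant.

Write $\tmix(x,\eps)$ for the total variation mixing time from the tuple $x$, and $\Delta(x)$ for the diameter of $\Cay(G,x)$. Throughout, $\eps\in(0,1)$ is fixed, $n\to\infty$, and $G$ and $x$ vary with $n$ subject to
\begin{equation}\label{eq:standing}
\log|G|\ge(\log n)^{100}.
\end{equation}

\begin{thm}\label{thm:all}
There is an absolute constant $C$ such that for every finite group $G$ with $n\ge(\log|G|)^{100}$, and every $x\in\Gamma_n(G)$,
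$$(1-o(1))\max\{t_*,\,n\log\Delta(x)\}\ \le\ \tmix(x,\eps)\ \le\ (1+o(1))\,t_*+Cn\log\Delta(x).$$
\end{thm}

In computations $n$ is much smaller than $\log|G|$. The second theorem allows $n$ to grow arbitrarily slowly.

\begin{thm}\label{thm:lie}
We have $\tmix(x,\eps)=(1+o(1))\,t_*$ in each of the following cases:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $G$ is a finite simple group of Lie type of bounded rank, and $x$ avoids a proportion $o(1)$ of $\Gamma_n(G)$;
\item $G=\SL_2(p)$, where $p$ belongs to a certain set of primes of density one, and $x\in\Gamma_n(G)$ is arbitrary.
\end{enumerate}
\end{thm}

Both theorems come from one criterion. Call a tuple \emph{expanding} if the simple random walk on its Cayley graph has spectral gap at least $1/\log n$.

\begin{thm}\label{thm:criterion}
Suppose the walk $(X_t)$ started at $x$ satisfies
\begin{equation}\label{eq:hyp}
\sum_{t\le3t_*}\Pb(X_t\text{ is not expanding})\le n^{-12}\,t_*.
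\end{equation}
Then $\tmix(x,\eps)=(1+o(1))\,t_*$.
\end{thm}

Gamburd and Pak~\cite{GP} derived expansion of $\Gamma_n(G)$ from expansion of the Cayley graphs of $G$, and~\cite{Mal} does the same for non-amenability. Theorem~\ref{thm:criterion} draws a stronger conclusion from a hypothesis of this kind: the walk gains $(1-o(1))\log n$ units of entropy per step, which is the largest sustainable rate.

A direct proof of this rate would need nearly Ramanujan Cayley graphs. Instead, we reveal the last $O(n\log\log n)$ moves. Given these, most entries are long random words which are independent of the conditional law of the entry being replaced, and they expand that law almost optimally. Revealing the moves costs far more entropy than one step gains. We spread this cost over a long auxiliary path, and this step needs no commutativity.

\smallskip

Section~\ref{sec:def} fixes notation. Sections~\ref{sec:crit}--\ref{sec:lie} deduce the three theorems from six lemmas, and Section~\ref{sec:ex} gives examples. The lemmas are proved in Section~\ref{sec:lemmas}. Section~\ref{sec:final} records the sources of several ideas and what remains open.

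\section{Definitions}\label{sec:def}

We call the entries of a tuple $x\in G^n$ its \emph{rows}. A \emph{move} with \emph{target} $i$ and \emph{source} $j\ne i$ replaces $x_i$ by $x_ix_j^{\pm1}$ or $x_j^{\pm1}x_i$. The graph $\Gamma_n(G)$ has the generating tuples as vertices and the moves as edges. The walk applies a uniformly random move at each step, and $P$ is its transition operator on $G^n$. We let $\tmix(x,\eps)$ be the first time at which its law is within total variation distance $\eps$ of the uniform law on the component of $x$. The \emph{continuous walk} $X(u)$ makes moves at rate $n$, so each row is a target at rate~$1$. The \emph{signed permutations}, which permute and invert rows, act transitively on the moves by conjugation.

Let $\rho$ be the regular representation, and $\ell^2_0(G)$ the space of functions of sum zero. Put $A_x=\frac1{2n}\sum_i(\rho(x_i)+\rho(x_i^{-1}))$, and let $\gap(x)$ be the least eigenvalue of $1-A_x$ on $\ell^2_0(G)$. We use the same notation for shorter tuples.

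Logarithms are natural, $c$ denotes positive constants, and $n$ is always large. Set
$$N=\log|G|,\qquad\Lambda=\log n,\qquad\kappa_0=\Lambda^{-13},\qquad L=\lceil\Lambda^{15}\rceil,\qquad s=\log(\Lambda L).$$

We write $H$ for entropy, $I$ for mutual information, $\un$ for the uniform law on $G$, and $\Hel(\nu)=\sum_z(\sqrt{\nu(z)}-\sqrt{\un(z)})^2$. The last quantity is convex in $\nu$. A law $\mu$ on $G^n$ has density $f_\mu=|G|^n\mu$ and \emph{deficiency} $\df(\mu)=nN-H(\mu)$. Let $T$ be Poisson with mean $sn$, and put
$$h(\mu)=H(\mu P)-H(\mu),\qquad\bar h(\mu)=\E\,h(\mu P^T),\qquad K(\mu)=\E\,H(\mu P^T)-H(\mu).$$
Moves are bijections, so $h(\mu)=I(\gamma;\gamma X)\ge0$ for $X\sim\mu$ and an independent random move $\gamma$. Telescoping gives
\begin{equation}\label{eq:budget}
\sum_{t\ge0}h(\mu P^t)\le\df(\mu),\quad\sum_{t\ge0}\bar h(\mu P^t)\le\df(\mu),\quad\sum_{t\ge0}K(\mu P^t)\le sn\df(\mu).
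\end{equation}
We say $\mu$ is \emph{clean} if both $\mu$ and $\E\,\mu P^T$ give mass at most $n^{-10}$ to the tuples which are not expanding.

\section{Expanding tuples}\label{sec:crit}

\subsection{Lemmas}

The first lemma bounds the entropy from above. There are about $4n^2$ moves, but most pairs of them commute.

\begin{lemma}\label{lem:count}
For $t\ge n\Lambda$ and any starting tuple, $X_t$ lies with probability $1-o(1)$ in a fixed set of size at most $(300n)^t$.
\end{lemma}

The next two bound it from below. One gives the optimal rate far from equilibrium, and the other removes the remaining deficiency quickly.

\begin{lemma}\label{lem:rate}
If $\mu$ is clean and $\alpha=\mu(\log f_\mu\ge\kappa_0nN)$, then
$$\bar h(\mu)+\frac{6K(\mu)}{\Lambda n}\ge(\alpha-o(1))\log n.$$
\end{lemma}

\begin{lemma}\label{lem:finish}
Let $1/(n\Lambda^3)\le\kappa\le\kappa_0$. If $\mu$ is clean and $\mu(\log f_\mu\ge\kappa nN)\ge\Lambda^{-2}$, then
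$$h(\mu)+\bar h(\mu)+\frac{K(\mu)}{sn}\ge\Lambda^5\kappa.$$
\end{lemma}

Property $(T)$ is used only for the very end of the walk.

\begin{lemma}\label{lem:spectrum}
On each component of $\Gamma_n(G)$, the eigenvalues of $P$ other than $1$ lie in $[-23/25,\,1-c/n]$. The lower bound holds on all of $G^n$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Let $\mu_t$ be the law of $X_t$. We have $\Pb(T>t_*)\le e^{-n}$. So by~\eqref{eq:hyp} and Markov's inequality, for all but $O(t_*/n)$ of the times $t\le2t_*$, every law $\mu\le2\mu_t$ is clean. Call the other times exceptional.

Let $\alpha_t=\mu_t(\log f_{\mu_t}\ge\kappa_0nN)$. Since $s=o(\Lambda)$, Lemma~\ref{lem:rate} and~\eqref{eq:budget} give
$$\sum_{t\le2t_*}\alpha_t\le(1+o(1))\,t_*.$$
Fix a small $\delta>0$. For $n\Lambda\le t\le(1-\delta^2)t_*$, Lemma~\ref{lem:count} shows that $\mu_t(X_t)\ge(300n)^{-t}/n$ with probability $1-o(1)$. Hence $\alpha_t=1-o(1)$ at these times, and the later terms sum to at most $(\delta^2+o(1))t_*$. So some $t\le(1+\delta)t_*$ has $\alpha_t\le2\delta$. At this time, condition on $\log f_{\mu_t}<\kappa_0nN$. The resulting density is at most $2e^{\kappa_0nN}$.

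We continue in rounds, with $\kappa=\kappa_0/2,\kappa_0/4,\dots$, ending with the first value below $2/(n\Lambda^3)$. A round starts from a law of deficiency at most $3\kappa nN$. We run the walk until the current law $\mu$ satisfies $\mu(\log f_\mu\ge\kappa nN)<\Lambda^{-2}$, and condition on the complement of this event. The density is then at most $2e^{\kappa nN}$.

There are at most $2\Lambda$ rounds, so the total discarded mass is at most $2\delta+2/\Lambda$. In particular the current law stays below $2\mu_t$. By Lemma~\ref{lem:finish} and~\eqref{eq:budget}, each round contains at most $9nN/\Lambda^5$ non-exceptional times. Thus all rounds together take $o(t_*)$ steps.

We now have a law on the component $\Omega$ of $x$ with $f_\mu\le2e^{2N/\Lambda^3}$. Its density with respect to the uniform law on $\Omega$ is no larger. By Lemma~\ref{lem:spectrum}, a further $O(nN/\Lambda^3)=o(t_*)$ steps bring it within $o(1)$ of uniform. As $\delta$ is arbitrary, this proves the upper bound.

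The same density bound shows that $\log|\Omega|=(1-o(1))nN$. The lower bound now follows from Lemma~\ref{lem:count}.
\qed

\section{Arbitrary finite groups}\label{sec:all}

We must show that the walk soon reaches expanding tuples and stays among them.

\subsection{Lemmas}

A \emph{length function} is a map $\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gg')\le\ell(g)+\ell(g')$. Given a family $\cF$ of length functions, an integer $v\ge1$ and $S\subset G$, put
$$\cl(S)=\{g\in G:\ \ell(g)\le2v\max\nolimits_S\ell\ \text{ for all }\ell\in\cF\},$$
where the maximum over the empty set is $0$. We say $\cF$ has \emph{dimension at most $v$} if every $E\subset G$ has a \emph{basis}: a subset $S$ with $|S|\le v$ and $E\subset\cl(S)$. A tuple is \emph{$(k,\theta)$-large} if for every $\ell\in\cF$, at least $k$ of its rows have $\ell\ge\theta$. Put $q_0=10^{-3}$.

\begin{lemma}\label{lem:spread}
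Suppose $\cF$ has dimension at most $v\le2n^{1/100}$, and $X(0)$ is $(1,\theta)$-large. Then $X(\lceil\Lambda^4\rceil)$ is $(q_0n,\theta e^{-\Lambda^6})$-large with probability at least $1-n^{-20}$.
\end{lemma}

Every family has dimension at most $\lceil\log_2|G|\rceil$, by the cube argument of~\cite{BSz}. Indeed, take a maximal sequence $s_1,\dots,s_k\in E$ whose $2^k$ ordered subproducts are distinct, and let $Q$ be the set of these. Then $k\le\log_2|G|$, and $E\subset Q^{-1}Q$ by maximality.

In the rest of this section, $\cF$ consists of the functions $\ell(g)=\|\rho(g)\phi-\phi\|$ with $\phi$ a unit vector in $\ell^2_0(G)$, and $v=\lceil\log_2|G|\rceil$. A $(qn,\theta)$-large tuple then has gap at least $q\theta^2/2$.

\begin{lemma}\label{lem:grow}
Let $n\ge N^{100}$ and $\Lambda/10\le u\le\Lambda/5$. Suppose $X(0)$ is $(q_0n,\theta)$-large. With probability at least $1-n^{-20}$, the tuple $X(u)$ is $(q_0n,\theta')$-large, where
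$$\theta'=\min\{n^{-1/50},\,n^{1/50}\theta\},$$
and if $\theta\ge n^{-1/50}$ then also $\gap(X(u))\ge1/2$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:all}}

We begin with a remark valid for all $n$ satisfying~\eqref{eq:standing}. Suppose that for some $u_0\ge1$,
\begin{equation}\label{eq:burn}
\Pb(X(u)\text{ is not expanding})\le n^{-14}\qquad\text{for }u_0\le u\le u_0+N.
\end{equation}
Start the discrete walk at the random tuple $X(u_0)$. The left side of~\eqref{eq:hyp} then has expectation at most
$$2n\int_0^{4t_*/n}\Pb(X(u_0+u)\text{ is not expanding})\,du\le8n^{-14}t_*.$$
So with probability $1-o(1)$, the tuple $X(u_0)$ satisfies~\eqref{eq:hyp} and is reached in at most $2nu_0$ moves. Theorem~\ref{thm:criterion} gives
\begin{equation}\label{eq:restart}
\tmix(x,\eps)\le2nu_0+(1+o(1))\,t_*.
\end{equation}

For every $\ell\in\cF$, the average of $\ell^2$ over $G$ is $2$. Hence $x$ is $(1,1/\Delta(x))$-large. Apply Lemma~\ref{lem:spread}, divide the remaining time up to $u$ into intervals with lengths in $[\Lambda/10,\Lambda/5]$, and apply Lemma~\ref{lem:grow} to each. This proves~\eqref{eq:burn} with $u_0=O(\Lambda^6+\log\Delta(x))$; there are fewer than $n$ intervals, since $\log\Delta(x)\le N$. As $n\Lambda^6=o(t_*)$, the upper bound follows from~\eqref{eq:restart}.

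For the lower bound, recall that $\Gamma_n(G)$ is connected for $n\ge2\log_2|G|$ (see~\cite{P1}). In our range it contains all but $o(1)$ of $G^n$. So Lemma~\ref{lem:count} gives the bound $(1-o(1))t_*$. For the other bound we may assume $\Delta=\Delta(x)\to\infty$. At least half of $G$ has word length at least $\Delta/2$ in $x$, since otherwise every element would be a product of two shorter ones. Thus in equilibrium a third of the rows are this long, with probability $1-o(1)$. But the mean word length of a row of $X_t$ is at most $(1+1/n)^t$, which is $o(\Delta)$ for $t\le(1-\delta)n\log\Delta$ and fixed $\delta>0$.
\qed

\section{Groups of Lie type}\label{sec:lie}

\subsection{Proof of Theorem~\ref{thm:lie}(i)}

Breuillard, Green, Guralnick and Tao~\cite{BGGT} proved that a uniformly random pair in $G$ has gap at least $c$ with probability $1-o(1)$ as $|G|\to\infty$, where $c$ depends only on the rank. Split a uniformly random $n$-tuple into pairs. By the Chernoff bound, it is expanding with probability at least $1-e^{-cn}$. The uniform law on $G^n$ is stationary, so Markov's inequality gives~\eqref{eq:hyp} for all but a proportion $O(n^{12}e^{-cn})$ of the tuples.
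\qed

\subsection{Proof of Theorem~\ref{thm:lie}(ii)}

Breuillard and Gamburd~\cite{BG} found a set of primes of density one for which the connected Cayley graphs of the groups $\SL_2(p)$ form a family of expanders. We need this only for generating sets of bounded size.

Let $\cF$ consist of the indicator functions of the complements of maximal subgroups. By Dickson's classification, a maximal subgroup is a Borel subgroup, is the normalizer of a torus, or has order at most $120$. Each is cut out in $G$ by polynomials of degree at most $120$ in the matrix entries. Given $E\subset G$, choose a minimal $S\subset E$ whose evaluation functionals on these polynomials span those of $E$. Every maximal subgroup containing $S$ contains $E$. So $\cF$ has dimension at most an absolute constant~$v$.

Every generating tuple is $(1,1)$-large. For $u\ge\lceil\Lambda^4\rceil$, apply Lemma~\ref{lem:spread} from time $u-\lceil\Lambda^4\rceil$. With probability at least $1-n^{-20}$, every maximal subgroup misses at least $q_0n$ rows of $X(u)$. Removing bases one after another, we find $\lfloor q_0n/v\rfloor$ disjoint generating sets of size at most $v$ among the rows. Hence $\gap(X(u))\ge c$. This proves~\eqref{eq:burn} with $u_0=\lceil\Lambda^4\rceil$, and~\eqref{eq:restart} is the upper bound.

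Some $v$ rows of $x$ generate $G$, so its component has at least $|G|^{n-v}$ vertices. Lemma~\ref{lem:count} gives the lower bound.
\qed

\section{Examples}\label{sec:ex}

Let $\diam(G)$ be the largest diameter of a connected Cayley graph of $G$. If $\log\diam(G)\le N^{9/10}$, then the diameter term in Theorem~\ref{thm:all} is $o(t_*)$ for every $x$. This holds for the three classes below, by~\cite{BSe}, by~\cite{BGT,PSz}, and by~\cite{BY}, respectively.

\begin{cor}
Let $(\log|G|)^{100}\le n\le\exp((\log|G|)^{1/100})$. The walk on $\Gamma_n(G)$ has cutoff at $n\log|G|/\log n$ from every starting tuple, if $G$ belongs to one of the following classes:
\begin{enumerate}[label=\emph{(\roman*)}]
\item symmetric and alternating groups,
\item finite simple groups of Lie type of bounded rank,
\item finite simple groups of Lie type over fields of bounded size.
\end{enumerate}
\end{cor}

The diameter term does occur. In the same range, the walk on $\Gamma_n(\mathbb Z/k)$ started at $(1,0,\dots,0)$ has mixing time of order $n\log k$.

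\section{Proofs of lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma~\ref{lem:count}}

A \emph{chain} is a subsequence of the moves in which consecutive terms share a row. A chain of length $d=\lceil25t/n\rceil$ exists with probability at most $\binom td(4/n)^{d-1}\le n2^{-d}=o(1)$. Suppose there is none. Give each move a level, the length of the longest chain ending with it. Sorting the moves by level does not change their product, and moves of one level involve disjoint rows. So the product is determined by the $t$ distinct pairs (level, target), together with the source, sign and side for each. There are at most $\binom{nd}t(4n)^t\le(300n)^t$ possibilities.
\qed

\subsection{Proof of Lemma~\ref{lem:spectrum}}

By~\cite{KKN}, the group generated by the Nielsen moves of $F_n$ has Kazhdan constant at least $c/\sqrt n$ with respect to these moves. They are permuted transitively by a finite group of automorphisms, so the spectral gap is at least $c/n$ by~\cite{PZ}.

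The five moves $x_j\mapsto x_kx_j$, $x_i\mapsto x_ix_j$, $x_j\mapsto x_k^{-1}x_j$, $x_i\mapsto x_ix_j^{-1}$, $x_i\mapsto x_ix_k^{-1}$, applied in this order, compose to the identity. Conjugating them by a random signed permutation gives moves $\gamma_1,\dots,\gamma_5$, each uniformly distributed. For a unit vector $\phi$ we have $2\le\sum_a\|\gamma_a\phi+\phi\|$. Hence $4\le25(2+2\langle P\phi,\phi\rangle)$.
\qed

\subsection{A one-step inequality}

For $X\sim\mu$, let $\eta(\mu)$ be the expectation of $\Hel(\nu)$, where $\nu$ is the law of a randomly chosen row given all the others. Let $\zeta$ be the probability that $X$ is not expanding. We claim that
\begin{equation}\label{eq:onestep}
h(\mu)\ge\frac{\eta(\mu)-2\zeta}{50\Lambda}.
\end{equation}

Put $\phi=\sqrt\mu$ and $\psi=P\phi$, and let $\mu_\gamma$ be the law of $\gamma X$ for a fixed move $\gamma$. Write
$$\frac{\mu P}{\mu_\gamma}=\frac{\psi^2}{\mu P}\cdot\Big(\frac{\mu P}{\psi\sqrt{\mu_\gamma}}\Big)^2,$$
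and evaluate at $\gamma X$ for a random $\gamma$. The first factor has mean $\|\psi\|^2$, and the bracket has mean $1$. Jensen's inequality and Lemma~\ref{lem:spectrum} give
$$h(\mu)\ge-\log\|P\phi\|^2\ge\langle\phi,(1-P^2)\phi\rangle\ge\tfrac2{25}\langle\phi,(1-P)\phi\rangle.$$
Now condition on the target, the side, and the other rows. If $X$ is expanding, these rows have gap at least $1/(2\Lambda)$. The corresponding term of $\langle\phi,(1-P)\phi\rangle$ is then at least $(1-\langle\sqrt\nu,\sqrt\un\rangle^2)/(2\Lambda)\ge\Hel(\nu)/(4\Lambda)$. This proves~\eqref{eq:onestep}.

\subsection{Revealing recent moves}\label{ss:window}

Lemmas~\ref{lem:rate} and~\ref{lem:finish} use the same experiment. Put
$$W=\Lambda e^{4s}\sim\Lambda^{65},\qquad m=\lfloor n/W\rfloor,\qquad J=\{1,\dots,m\},\qquad n_0=n-\lceil n/\Lambda^{14}\rceil.$$
Choose independently a tuple $X\sim\mu$, a uniform signed permutation $\pi$, a uniform index $r\in(n-m,n]$, and the sequence $\sigma$ of the $T$ moves made by the continuous walk in time $s$. Let
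$$Y=\sigma\pi X,\qquad y=Y_r,\qquad\cZ=(Y_1,\dots,Y_{r-1},\pi,T,r).$$
We call the rows of $\pi X$ \emph{old}. Let $\bar\nu$ be the law of $y$ given $\cZ$, and $\nu$ its law given $(\cZ,\sigma)$. Then
\begin{equation}\label{eq:three}
I(y;\sigma\mid\cZ)\le\frac{K(\mu)}m,\qquad\E\Hel(\bar\nu)\le\E\,\eta(\mu P^T),\qquad I(j;yY_j\mid\cZ)\le\bar h(\mu),
\end{equation}
where $j$ is independent and uniform in $J$. The first inequality is the chain rule applied to $I(Y;\sigma\mid\pi,T)=K(\mu)$. For the others, note that given $T$, the tuple $\pi^{-1}Y$ has law $\mu P^T$ and is independent of $(\pi,r)$. The second inequality is then convexity. In the third, revealing $Y_{r+1},\dots,Y_n$ can only increase the information. What results is the entropy gained by the move $Y_r\mapsto Y_rY_j$, given $(\pi,T,r)$. In the coordinates $\pi^{-1}Y$ this is a uniform move, and forgetting $(\pi,r)$ can only increase the entropy of its outcome.

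The \emph{cluster} of a row $i$ is found by starting with $\{i\}$ and reading $\sigma$ backwards. Whenever a move involves a row of the current set, we add its other row. The move is \emph{internal} if both rows were already present. A cluster is dominated by a Yule process of rate $2$, whose size at time $u$ is geometric with mean $e^{2u}$. Moves within a set of size $k$ occur at rate at most $k^2/(n-1)$. Hence, for two given rows, the probability that their clusters meet or have an internal move is $O(e^{4s}/n)$.

Suppose the cluster of $i$ has no internal move. Then $Y_i$ is a word in distinct old rows of the cluster. Also, when the old rows are written as words in $Y$, the letter $Y_i^{\pm1}$ occurs only in rows of the cluster, and at most once in each. Until an internal move occurs, the length of the first word and the number of rows containing $Y_i^{\pm1}$ each evolve as a Yule process of rate~$1$.

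Mark the first $m$ and the last $m$ rows. Call a marked row \emph{good} if
\begin{itemize}
\item its cluster has no internal move, has size at most $\Lambda e^{2s}$, and meets no other marked cluster;
\item both Yule populations above have size at least $L$;
\item the marked clusters together have size at most $n/\Lambda^{20}$.
\end{itemize}
Otherwise call it \emph{bad}. This depends only on $\sigma$. Each marked row is bad with probability $O(me^{4s}/n+Le^{-s}+1/\Lambda)=O(1/\Lambda)$.

Let $D$ be the union of the clusters of $r,\dots,n$, and let $\sigma_1$ consist of the moves met in building them. Every other move commutes with all later moves of $\sigma_1$. So $\sigma=\sigma_2\sigma_1$, where $\sigma_1$ acts within $D$, and $\sigma_2$ does not involve the rows $r,\dots,n$. Therefore, given $(\sigma,\pi,r)$:
\begin{equation}\label{eq:factor}
\nu\text{ is the law of row $r$ of $\sigma_1\pi X$, given rows $1,\dots,r-1$ of $\sigma_1\pi X$.}
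\end{equation}
In particular, $(\cZ,\sigma)$ determines the old rows outside $D$.

\subsection{Spreading the deficiency}

We next show that a few predictable rows of $X$ make $y$ predictable. Reveal the rows of $X$ in a uniformly random order. Let $e^{\iota_i}/|G|$ be the conditional probability of the value revealed at step $i$. Then $\iota_i\le N$ and $\sum_i\iota_i=\log f_\mu(X)$. Let $V_b$ be the number of $i\le n_0$ with $\iota_i\ge b$. We claim that for $b\ge\Lambda^2$, $a>0$ and $0<q<1$,
\begin{equation}\label{eq:container}
\Pb\big(|G|\nu(y)\ge e^{b/4}\big)\ge(1-o(1))(1-e^{-qL})\Big(\Pb(V_b\ge a)-\frac{qn}a\Big)-e^{-b/4}.
\end{equation}

Fix $(\sigma,r)$ with $r$ good. There is a set $A\subset D$ of size $L$ such that each old row in $A$ has the form $gy^{\pm1}g'$, with $g,g'$ determined by $(\cZ,\sigma)$. Order the positions so that $D$ comes last, and note that $|D|\le n-n_0$. Through $\pi$, this induces a uniformly random order on the rows of $X$.

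For $i\le n_0$, let $S_i$ be the set of values which, just before step $i$, have conditional probability at least $e^b/|G|$ for some unrevealed row. This set is determined by $(\cZ,\sigma)$, and $|S_i|\le n|G|e^{-b}$. Let $q_i$ be the proportion of unrevealed rows whose value lies in $S_i$, and stop at the first $i\le n_0$ with $q_i\ge q$.

Condition on $X$. Given the order so far, $\iota_i\ge b$ has probability at most $q_i$. So the probability that $V_b\ge a$ and we never stop is at most $qn/a$. If we stop at $i$, the rows placed in $A$ form a uniform $L$-subset of the unrevealed rows. One of them has its value in $S_i$ with probability at least $1-e^{-qL}$. In that event $y$ lies in a set determined by $(\cZ,\sigma)$, of size at most $Ln^2|G|e^{-b}\le|G|e^{-b/2}$. The points of this set with $|G|\nu<e^{b/4}$ have total mass at most $e^{-b/4}$. This proves~\eqref{eq:container}.

\subsection{Proof of Lemma~\ref{lem:rate}}

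We may assume $\alpha\ge1/\Lambda$. Let $\mu'$ be $\mu$ conditioned on $\log f_\mu\ge\kappa_0nN$. Revealing whether this event occurred adds at most $\log2$ to a mutual information. Hence $\bar h(\mu)\ge\alpha\bar h(\mu')-\log2$, and likewise for $K$. Also $f_{\mu'}\ge f_\mu$ on the support of $\mu'$. So it suffices to treat the case $\alpha=1$, assuming only that $X$ is expanding with probability $1-o(1)$.

Put $b=\kappa_0N/2$. At least $\kappa_0n/2$ of the $\iota_i$ are at least $b$, so $V_b\ge\kappa_0n/4$. Let $S=\{z:|G|\nu(z)\ge e^{b/4}\}$. By~\eqref{eq:container} with $q=\kappa_0/\Lambda$, we have $\Pb(y\in S)=1-o(1)$. Put
$$M=\lceil\Lambda^2W\rceil,\qquad K=K(\mu),\qquad\beta=H(j\mid\cZ,yY_j).$$
By~\eqref{eq:three}, $\bar h(\mu)\ge\log m-\beta$. We must bound $\beta$.

\smallskip\noindent\emph{Step 1: a long path with large entropy.}
Given $\cZ$, define a Markov chain from $y_0=y$, using new randomness. From $y_{a-1}$, choose $j_a\in J$ uniformly. Then sample $(y_a,j'_a)$ from the conditional law of $(y,j)$ given $\cZ$ and $yY_j=y_{a-1}Y_{j_a}$. Thus $y_a=y_{a-1}Y_{j_a}Y_{j'_a}^{-1}$.

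The pairs $(y_{a-1},j_a)$ and $(y_a,j'_a)$ are exchangeable. So the chain is reversible with stationary law $\bar\nu$, and reversal interchanges the two sequences of indices. In particular, given $\cZ$, each of $(j_a)_{a\le M}$ and $(j'_a)_{a\le M}$ is uniform on $J^M$. For $w=(j_1,j'_1,\dots,j_M,j'_M)$ we have
$$H(w\mid\cZ,\sigma,y_0)=H(w\mid\cZ,y_0)=M(\log m+\beta).$$
Given $w$ and $\cZ$, the endpoints determine each other. Since $H(y_M\mid\cZ,\sigma)\le H(y\mid\cZ)$, the first inequality in~\eqref{eq:three} gives
\begin{align*}
H(w\mid\cZ,\sigma,y_M)&=H(w\mid\cZ,\sigma,y_0)+H(y\mid\cZ,\sigma)-H(y_M\mid\cZ,\sigma)\\
&\ge M(\log m+\beta)-K/m.
\end{align*}
Let $(\tilde y,\tilde w)$ be a conditionally independent copy of $(y,w)$ given $(\cZ,\sigma,y_M)$. Let $\omega\in J^{4M}$ be $w$ followed by the reverse of $\tilde w$, and put $Y(\omega)=Y_{\omega_1}Y_{\omega_2}^{-1}\cdots Y_{\omega_{4M}}^{-1}$. Then $\tilde y=yY(\omega)$, both $y$ and $\tilde y$ have law $\nu$ given $(\cZ,\sigma)$, and
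\begin{equation}\label{eq:lower}
H(\omega\mid\cZ,\sigma,y)\ge2M(\log m+\beta)-K/m.
\end{equation}

\smallskip\noindent\emph{Step 2: few indices of $\omega$ are bad.}
Let $\xi$ be the proportion of bad rows in $J$, so $\E\xi=o(1)$. Consider any one of the four sequences of length $M$ which make up $\omega$, and let $B$ count its bad terms. If the sequence were independent of $\sigma$ given $\cZ$, we would have $\E e^{B-2M\xi}\le1$. Its actual mutual information with $\sigma$ given $\cZ$ is at most $K/m$, by data processing. The variational formula for relative entropy gives $\E B\le K/m+o(M)$. So $\omega$ has on average at most $4K/m+o(M)$ bad terms.

\smallskip\noindent\emph{Step 3: a weighted count of paths.}
Give good rows weight $1$ and bad rows weight $1/m$, and let $a(\omega)$ be the product of the weights of the terms of $\omega$. Let $\phi=\sqrt\nu$ on $S$ and $\phi=m^{-2M}\sqrt\nu$ elsewhere. Put
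$$\Xi=\sum_{\omega\in J^{4M}}a(\omega)\sum_{z\in G}\phi(z)\,\phi(zY(\omega)).$$
Jensen's inequality gives
$$H(y,\omega\mid\cZ,\sigma)+\E\log\big(a(\omega)\phi(y)\phi(\tilde y)\big)\le\E\log\Xi.$$
Here $\E\log(\phi(y)\phi(\tilde y))=-H(y\mid\cZ,\sigma)-o(M\Lambda)$, because $\Pb(y\notin S)=o(1)$. With Step 2, we obtain
\begin{equation}\label{eq:upper}
H(\omega\mid\cZ,\sigma,y)\le\E\log\Xi+4\Lambda K/m+o(M\Lambda).
\end{equation}

\smallskip\noindent\emph{Step 4: estimating $\Xi$.}
Fix $(X,\pi,\sigma,r)$. We always have $\Xi\le m^{4M}$, so we may discard an event of probability $o(1)$. Assume that $X$ is expanding and that the marked clusters have total size at most $n/\Lambda^{20}$.

Let $R$ be the set of positions outside $D$ and outside the clusters of bad rows of $J$. Replace $\pi$ by $\tau\pi$, where $\tau$ is a uniform signed permutation of $R$. This preserves the law of the experiment. By~\eqref{eq:factor} it does not change $\nu$ or $\phi$, and it does not change the bad rows $Y_j$. The good rows are words of length at least $L$, on disjoint sets of positions in $R$.

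A given $\omega$ involves at most $4M\Lambda e^{2s}=n^{o(1)}$ positions of $R$, and its term in $\Xi$ is nonnegative. So at the cost of a factor $2$, we may sample these positions with replacement when averaging over $\tau$. The good rows then become independent, and $\E\rho(Y_j^{\pm1})=A^k$ for some $k\ge L$. Here $A$ is the averaging operator of the old rows in $R$, whose gap is at least $\lambda=1/(2\Lambda)$.

We need to control the negative spectrum of $A$. Suppose a unit vector $e$ in an irreducible representation has eigenvalue below $-1+\lambda/4$. Then $\langle A(e\otimes\bar e),e\otimes\bar e\rangle>1-\lambda/2$. The invariant part of $e\otimes\bar e$ has squared norm equal to the reciprocal of the dimension, so the dimension is $1$. If two distinct characters $\chi,\chi'$ had such eigenvalues, then $\chi\bar\chi'$ would have eigenvalue above $1-\lambda$. So there is at most one. On the orthogonal complement of this character and the constants,
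$$\|A^k\|\le(1-\lambda/4)^L\le1/m.$$
Moreover $\langle\phi,\sqrt\un\rangle\le e^{-b/8}+m^{-2M}\le2m^{-2M}$, by~\eqref{eq:standing}. So the two excluded lines contribute at most $8$ to the sum over $\omega$.

On the complement, each good index which occurs exactly once in $\omega$ contributes a factor $1/m$. Label each term of $\omega$ as bad, good and single, or good and repeated. Summing over the value of a term of either of the first two kinds gives at most $1$. The terms of the third kind take at most $2M$ distinct values, and so can be chosen in at most $m^{2M}(2M)^{4M}$ ways. Hence $\E_\tau\Xi\le2(6M)^{4M}m^{2M}+16$. Since $\log M=o(\Lambda)$,
$$\E\log\Xi\le2M\log m+o(M\Lambda).$$

Comparing~\eqref{eq:lower} with~\eqref{eq:upper} gives $2M\beta\le5\Lambda K/m+o(M\Lambda)$. As $mM\ge\Lambda^2n/2$, we conclude that $\beta\le6K/(\Lambda n)+o(\Lambda)$. Finally, $\log m=(1-o(1))\Lambda$.
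\qed

\subsection{Proof of Lemma~\ref{lem:finish}}

Put $b=N/\Lambda^{12}$. Let $H_i$ be the value of $\Hel$ at the conditional law of the $i$-th revealed row. By convexity, $\E H_i\le\eta(\mu)$. If $\sum\iota_i\ge\kappa nN$, then either $\sum\min(\iota_i,b)\ge\kappa nN/2$, or at least $\kappa n/2$ indices have $\iota_i\ge b$. So one of the following three events has probability at least $\Lambda^{-2}/3$.

\smallskip\noindent\emph{Case 1: $\sum\min(\iota_i,b)\ge\kappa nN/2$.}
For $z\ge0$ we have
$$z\min(z^{1/b},e)\le1+(1+1/b)(z-1)+11(\sqrt z-1)^2.$$
For $z\le4$ this follows from $z^{1/b}\le1+(z-1)/b$, and for $z\ge4$ from $(\sqrt z-1)^2\ge z/4$. Applying it to the successive conditional densities gives
$$\E\exp\Big(\sum_i\min(\iota_i,b)/b-11\sum_iH_i\Big)\le1.$$
So the event has probability at most $\exp(-\kappa n\Lambda^{12}/4)+44\,\eta(\mu)/(\kappa\Lambda^{12})$. Since $\kappa n\ge\Lambda^{-3}$, we get $\eta(\mu)\ge\Lambda^9\kappa$. By~\eqref{eq:onestep}, $h(\mu)\ge\Lambda^5\kappa$.

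\smallskip\noindent\emph{Case 2: at least $\kappa n/4$ indices $i>n_0$ have $\iota_i\ge b$.}
We have $\Pb(\iota_i\ge b)\le2\E H_i$. Hence $2(n-n_0)\eta(\mu)\ge\kappa n/(12\Lambda^2)$, and again $\eta(\mu)\ge\Lambda^9\kappa$.

\smallskip\noindent\emph{Case 3: $V_b\ge\kappa n/4$.}
By~\eqref{eq:container} with $q=\kappa/\Lambda^3$,
$$\Pb\big(|G|\nu(y)\ge e^{b/4}\big)\ge\Lambda^{-6}\min(1,L\kappa)\ge\Lambda^7\kappa.$$
So one of the events $|G|\bar\nu(y)\ge e^{b/8}$ and $\nu(y)/\bar\nu(y)\ge e^{b/8}$ has probability at least $\Lambda^7\kappa/2$. If it is the first, then $\E\Hel(\bar\nu)\ge\Lambda^7\kappa/4$. By~\eqref{eq:three} and~\eqref{eq:onestep}, $\bar h(\mu)\ge\Lambda^5\kappa$. If it is the second, write $I(y;\sigma\mid\cZ)$ as the $\bar\nu$-average of the nonnegative function $z\log z-z+1$ at $z=\nu/\bar\nu$. This gives $K(\mu)/m\ge(b/8-1)\Lambda^7\kappa/2$. Since $b\ge\Lambda^{88}$ and $sn/m\le\Lambda^{66}$, we get $K(\mu)/(sn)\ge\Lambda^5\kappa$.
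\qed

\subsection{Proof of Lemma~\ref{lem:spread}}

Put $k_0=\lceil v\Lambda^2\rceil$. We first show that in time $1/10$, with probability at least $1-n^{-30}$, the following holds for all $\ell\in\cF$, all $\theta>0$ and all $k_0\le k\le q_0n$ at once:
\begin{equation}\label{eq:double}
\text{if $k$ rows had $\ell\ge\theta$, then $1.05k$ rows now have $\ell\ge\theta/n$.}
\end{equation}

A \emph{trace} is the set of rows outside $\cl(S)$, where $S$ is a set of at most $v$ initial rows. There are at most $(n+1)^v$ traces. Taking for $S$ a basis of the rows with $\ell<\theta$, we get a trace between $\{\ell\ge2v\theta\}$ and $\{\ell\ge\theta\}$. So there are traces $E,E'$ with
$$\{\ell\ge\theta\}\subset E\subset\{\ell\ge\theta/2v\}\subset\{\ell\ge\theta/4v\}\subset E'\subset\{\ell\ge\theta/8v^2\}.$$
If $|E'|\ge2k$, then with probability $1-e^{-ck_0}$ at least $0.9|E'|$ of its rows are never targeted, which is enough.

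Otherwise $|E'|<2q_0n$. Expose the moves with target in $E$. With probability $1-e^{-ck_0}$, at least $0.9|E|$ of its rows are never targeted, and at least $0.089|E|$ are targeted exactly once, from distinct sources outside $E'$. Now expose the moves with target outside $E'$, which are independent for different targets. With probability $1-e^{-ck_0}$, at least $0.08|E|$ of those sources are never targeted, and at least $0.08|E|$ rows outside $E'$ are targeted exactly once, from an untargeted row of $E$. These are all Chernoff bounds. By the triangle inequality, $1.06|E|$ rows end with $\ell\ge\theta/4v$. A union bound over pairs of traces proves~\eqref{eq:double}.

Next we show that in time $u=\lceil\Lambda\rceil/10$, a $(1,\theta)$-large tuple becomes $(k_0,\theta e^{-2\Lambda^2})$-large with probability $1-o(1)$. Let $S_1$ be a basis of the rows, $S_2$ a basis of the remaining rows, and so on. Put $U=S_1\cup\dots\cup S_{k_0}$, so $|U|\le n^{1/10}$. The rows whose formal words contain a given letter of $U$ multiply as a Yule process of rate $1$, until some move joins two rows containing letters of $U$. Such a move has probability $O(|U|^2e^{2u}/n)=o(1)$. Also $vk_0e^{-u}=o(1)$, and the total length of all words has mean $ne^u$. So with probability $1-o(1)$, all words have length at most $n^2$, and each letter of $S_1$ occurs in at least $k_0$ words which contain no other occurrence of a letter of $U$.

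Fix $\ell\in\cF$. If some initial row outside $U$ has $\ell\ge\theta/n^4$, then each $S_a$ has a row with $\ell\ge\theta/(2vn^4)$, and we apply~\eqref{eq:double} $\lceil\Lambda\rceil$ times. If not, take a letter of $S_1$ with $\ell\ge\theta/2v$. Its $k_0$ words have $\ell\ge\theta/2v-\theta/n^2$. This proves the claim.

The initial rows are also words in the final rows, of total mean length $ne^u$. So even after a failed attempt the tuple is $(1,\theta n^{-30})$-large, outside an event of probability $n^{-25}$. Make attempts until one succeeds. More than $\Lambda^2$ are needed with probability at most $2^{-\Lambda^2}$. Then apply~\eqref{eq:double} for the remaining time. The number of large rows reaches $q_0n$ in time $O(\Lambda)$ and stays there. In total $\theta$ is divided by $e^{O(\Lambda^5)}$.
\qed

\subsection{Proof of Lemma~\ref{lem:grow}}

Put $x=X(0)$ and $k=e^u-1$. Let $Q$ be the law of a product $w$ of independent uniform letters $x_i^{\pm1}$, whose length is geometric on $\{0,1,\dots\}$ with mean $k$. Then
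\begin{equation}\label{eq:resolvent}
\E\rho(w)=(1+k(1-A_x))^{-1}.
\end{equation}

\smallskip\noindent\emph{Step 1: the rows resemble samples from $Q$.}
Divide the rows of $X(u)$ at random into blocks, with sizes between $n^{1/4}$ and $2n^{1/4}$. Invert each row with probability $1/2$, which affects neither conclusion. Within a block, explore the words one at a time backwards in time, revealing only the moves aimed at their current letters. Abandon a word if it exceeds $\Lambda e^u$ letters, or reaches a row already seen in the block. Until then it grows as a Yule process, each new letter having uniform index, sign and side. The random inversion makes the sign of the original letter uniform too.

At most $2n^{1/4}\Lambda e^u$ rows are seen, and $e^u\le n^{1/5}$. So given the previous explorations, each word has law within $o(1)$ of $Q$. Thus with probability $1-\exp(-cn^{1/4})$, the block agrees with an independent sample from $Q$ outside a proportion $10^{-4}$ of its entries.

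\smallskip\noindent\emph{Step 2: $Q(\ell\ge R)>1/100$ for all $\ell\in\cF$, where $R=c\min(1,\sqrt k\,\theta)$.}
Suppose not, and let $w^*$ be the maximum of $\ell$ over the prefixes of $w$. After any stopping time, the rest of $w$ is an independent copy of $w$. Hence $\Pb(w^*\ge2R)\le1/99$. A letter with $\ell\ge4R$ forces $w^*\ge2R$, so such letters make up a proportion at most $1/k$ of $x$. Replace them by the identity. The new tuple is $(q_0n/2,\theta)$-large, and the new word $\hat w$ still has $\Pb(\hat w^*\ge2R)\le1/99$. Its letters have $\ell<4R$, so $\Pb(\hat w^*\ge6Rj)\le99^{-j}$ for $j\ge1$. Therefore $\E\ell(\hat w)^2\le40R^2$. But~\eqref{eq:resolvent} gives $\E\ell(\hat w)^2\ge\min(1,kq_0\theta^2/4)$. This is a contradiction when $c$ is small.

\smallskip\noindent\emph{Step 3: all $\ell$ at once.}
Consider an independent sample of size $B\ge n^{1/4}$ from $Q$. With probability at least $1-(B+1)^ve^{-cB}$, every set $S$ of at most $v$ sample points with $Q(\cl(S))\le0.99$ leaves at least $B/200$ sample points outside $\cl(S)$. Given $\ell$, let $S$ be a basis of the sample points with $\ell<R/2v$. Then $\cl(S)\subset\{\ell<R\}$. By Step 2, at least $B/200$ sample points have $\ell\ge R/2v$. Summing over blocks, $X(u)$ is $(q_0n,R/2v)$-large. Since $v\le2n^{1/100}$, we have $R/2v\ge\theta'$.

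Finally, if $\theta\ge n^{-1/50}$, the operator~\eqref{eq:resolvent} has norm $o(1)$ on $\ell^2_0(G)$. By the matrix Chernoff bound~\cite{AW}, each sample has gap at least $3/4$ with probability $1-2|G|e^{-cB}$. Changing a proportion $10^{-4}$ of the entries and averaging over blocks gives $\gap(X(u))\ge1/2$. All failure probabilities above sum to less than $n^{-20}$.
\qed

\section{Final remarks}\label{sec:final}

\subsection{}
Several ingredients have earlier sources. Using commutation to sharpen the counting bound is due to Christofides~\cite{Chr}, for row reduction of matrices. Conditioning on all rows but one, after a burn-in, is the strategy of Pillai and Smith~\cite{PS}. Passing from a small entropy deficiency to mixing through the spectral gap follows Salez~\cite{Sal}. In Lemma~\ref{lem:grow}, Step 2 is the argument of Hoffmann-J{\o}rgensen~\cite{HJ}, and Step 3 is sample compression in the sense of Littlestone and Warmuth. Cubes were used to control Cayley Laplacians by Basu, Kothari, Liu and Meka~\cite{BKLM}.

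\subsection{}
The proof of Theorem~\ref{thm:lie}(i) applies to any family of groups satisfying~\eqref{eq:standing} in which a random $n$-tuple is expanding with probability $1-n^{-13}$. By the Alon--Roichman theorem, this includes all such groups with $n\ge C\log|G|$. The restriction on $p$ in Theorem~\ref{thm:lie}(ii) comes only from~\cite{BG}.

\subsection{}
Our method needs $n\to\infty$, and says nothing about cutoff for fixed $n$. We also do not know whether Theorem~\ref{thm:all} holds down to $n\ge2\log_2|G|$, or whether there is cutoff when its diameter term dominates. The exponents $100$ have not been optimized.

\end{document}
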